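\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Tt}{\mathfrak T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}

\title[Two arbitrary matrix weights]{Riesz Transforms and Commutators with Two Arbitrary Matrix Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma,\Omega$ be matrix measures on $\R^d$ without common point masses. We prove that the Riesz transforms are bounded from $L^2(\Sigma)$ to $L^2(\Omega)$ if and only if the joint $A_2$ condition holds and the operators and their adjoints satisfy local testing conditions on polynomials of degree at most $d$. No doubling, pivotal or energy hypothesis is imposed. The conditions are sufficient for every smooth standard kernel. As a consequence, we characterize the boundedness of commutators with a matrix symbol between two arbitrary matrix-weighted $L^2$ spaces.

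For scalar measures and the Cauchy and Beurling transforms, testing on indicators of squares suffices. This proves the Nazarov--Treil--Volberg conjecture for these two operators. For $d\geq2$ we also show that the testing theorem fails for standard kernels with only $d-1$ derivatives.
\end{abstract}

\maketitle

\section*{Introduction and the main results}

This paper concerns $L^2$ inequalities for singular integrals and their commutators with two unrelated matrix weights. The two-weight theory of commutators goes back to Bloom \cite{Bloom}. Isralowitz, Pott and Treil \cite{IPT} treated matrix symbols and two matrix $\mathcal A_p$ weights. In the same setting, Li, Liang, Shen and Wick \cite{LLSW} characterized boundedness and compactness for a single non-degenerate kernel. Other recent results on matrix $\mathcal A_p$ weights appear in \cite{BYY,HQ,LL}. For arbitrary weights, \cite{IPT} gives a necessary oscillation condition and a stronger sufficient condition with Orlicz bumps, but no characterization.

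Without the Muckenhoupt hypothesis, the commutator problem is a case of the two-weight problem for the singular integral itself, with matrix measures. For scalar measures, the Nazarov--Treil--Volberg conjecture predicts that boundedness is equivalent to a Poisson $A_2$ condition together with testing on indicators of cubes; see \cite{NTV}. For the Hilbert transform this was proved by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{Lacey}, and Hyt\"onen \cite{Hyt} allowed common point masses.

In higher dimensions, the results known to us have a further hypothesis. It may be an energy condition \cite{SSU}, uniformly full dimension \cite{LW}, support of one measure on a line or circle \cite{LSSUW}, or doubling \cite{ASU}. Polynomial testing was used by Rahm, Sawyer and Wick \cite{RSW}, again with an energy condition. For matrix measures, Bickel, Culiuc, Treil and Wick \cite{BCTW} proved a testing theorem for well localized dyadic operators.

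Let $\Sigma,\Omega$ be locally finite Borel measures on $\R^d$ with values in the positive semidefinite $m\times m$ matrices. Let $0<\lambda\leq d$, and let $K$ be a scalar kernel of size $|x-y|^{-\lambda}$. Put
$$
 Tf(x)=\int K(x,y)\,d\Sigma(y)f(y),\qquad
 A=\sup_Q\frac{\big(\tr\Omega(Q)\Sigma(Q)\big)^{1/2}}{\ell(Q)^\lambda}.
$$
Let $\Nn$ be the norm of $T:L^2(\Sigma)\to L^2(\Omega)$. Let $\Tt$ be the best constant in
\begin{equation}\label{eq:testing}
 \|\one_QT(\one_QP)\|_{L^2(\Omega)}\leq\Tt\,\|\one_QP\|_{L^2(\Sigma)},
\end{equation}
where $Q$ is a cube and $P$ is a $\C^m$-valued polynomial of degree at most $d$. Define $\Tt^*$ in the same way for the adjoint. For singular kernels these constants are suprema over smooth truncations.

\medskip
\noindent\textbf{Theorem A.}
For every smooth standard kernel,
$$
 \Nn\lesssim A+\Tt+\Tt^*.
$$
If $\Sigma$ and $\Omega$ have no common point mass, then for the family of Riesz transforms, and for every other elliptic family,
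$$
 \Nn\simeq A+\Tt+\Tt^*.
$$
The constants do not depend on the measures. See Theorem~\ref{thm:main}.

\medskip
To our knowledge, Theorem A is new for scalar measures when $d\geq2$, and for the Hilbert transform when $m\geq2$.

Next let $U,V$ be positive definite matrix functions and let $B$ be a matrix symbol. We assume only that $V$, $B^*VB$, $U^{-1}$ and $BU^{-1}B^*$ are locally integrable. As in \cite{IPT,LLSW}, consider
$$
 \widehat\omega_Q(B)=\frac1{|Q|}\bigg(\int_Q\int_Q
 \|V^{1/2}(x)(B(x)-B(y))U^{-1/2}(y)\|_{\rm HS}^2\,dy\,dx\bigg)^{1/2}.
$$
Let $\Tt_B$ and $\Tt_B^*$ be the local testing constants of the commutators $C_{B,R_j}=[M_B,R_j\otimes I_m]$ and of their adjoints. The test functions are, respectively,
$$
 \one_QU^{-1}(P_0+B^*P_1)\qquad\text{and}\qquad\one_QV(P_0+BP_1),
$$
where $P_0,P_1$ are vector polynomials of degree at most $d$.

\medskip
\noindent\textbf{Theorem B.}
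With constants depending only on $d$ and $m$,
$$
 \max_j\|C_{B,R_j}\|_{L^2(U)\to L^2(V)}\simeq\sup_Q\widehat\omega_Q(B)+\Tt_B+\Tt_B^*.
$$
See Theorem~\ref{thm:comm}.

\medskip
For scalar measures $\sigma,\omega$, let $\Tt_0,\Tt_0^*$ be the testing constants with $P=1$. The Poisson $A_2$ constant is given by
$$
 \mathcal A^2=\sup_{z,r}\bigg(\sigma(B(z,r))\int\frac{d\omega(x)}{(r+|x-z|)^{2\lambda}}
 +\omega(B(z,r))\int\frac{d\sigma(y)}{(r+|y-z|)^{2\lambda}}\bigg).
$$

\medskip
\noindent\textbf{Theorem C.}
Let $\sigma,\omega$ be measures on $\C$ with no common point mass. For the Cauchy transform ($\lambda=1$) and for the Beurling transform ($\lambda=2$),
$$
 \Nn\simeq\mathcal A+\Tt_0+\Tt_0^*.
$$
On the real line, the upper estimate holds for every smooth standard kernel. See Theorem~\ref{thm:indicator}.

\medskip
The last assertion contains the theorem of \cite{LSSU,Lacey}, which is not used in the proof. The kernels in \cite{LLSW} are only H\"older continuous. For arbitrary weights this is not enough.

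\medskip
\noindent\textbf{Theorem D.}
Let $d\geq2$. The estimate $\Nn\lesssim\mathcal A+\Tt+\Tt^*$ fails, for scalar measures, in the class of Calder\'on--Zygmund operators whose kernels satisfy the standard estimates up to order $d-1$. See Theorem~\ref{thm:counter}.

\subsection*{Proof strategy}
We expand in the weighted Alpert wavelets of \cite{RSW}, over the random grids of Nazarov, Treil and Volberg \cite{NTVTb}. The main task is to bound the part in which $f$ is at a coarser scale than $g$.

The usual paraproduct uses the average of $f$ over a cube $J$. We use instead an average $F_J$ that also sees the $s$th ancestor of $J$, with weight $2^{-(2d+1)s}$. It is a tree analogue of the quotient of Poisson integrals $P(f\sigma)/P\sigma$. The weight decays fast enough for $A$ to control the tails. It decays slowly enough for vanishing moments up to degree $d$ to compensate for it. The error terms are then bounded by $A$ alone, and this takes the place of the energy condition.

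Two main terms remain. One is a paraproduct in the averages $F_J$. The other acts on the difference between $F_J$ and the polynomial projection of $f$ on $J$. These differences evolve down the tree by contractions. We prove a Carleson embedding lemma for each term, adapting an interpolation argument of Culiuc and Treil \cite{CT}. No stopping cubes are needed.

\subsection*{Further comments}
We do not prove that constants can replace polynomials for the Riesz transforms when $d\geq2$, or for matrix measures. We do not treat common point masses or $p\neq2$.

\section{Definitions and the testing theorem}

Cubes are half-open and have sides parallel to the axes. For a dyadic cube $I$, we write $c_I$ for its center, $\widehat I=I^{(1)}$ for its parent, $I^{(s)}$ for its $s$th ancestor and $\ch^t(I)$ for its descendants of generation $t$. We put $\|f\|_\Sigma^2=\int\langle d\Sigma\,f,f\rangle$, and omit the subscript when the space is clear.

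A \emph{smooth standard kernel} is a bounded Borel function $K$ on $\R^d\times\R^d$, of class $C^{d+2}$ off the diagonal, such that
\begin{equation}\label{eq:kernel}
 |\partial_x^\alpha\partial_y^\beta K(x,y)|\leq C_K|x-y|^{-\lambda-|\alpha|-|\beta|}
\end{equation}
for $|\alpha|+|\beta|\leq d+2$. No estimate will depend on $\|K\|_\infty$. The operator $T$ is defined on compactly supported $f\in L^2(\Sigma)$, and $T^*g(y)=\int\overline{K(x,y)}\,d\Omega(x)g(x)$.

An \emph{elliptic family} is a finite set of convolution kernels $K^j(x-y)$ that are smooth off the origin, homogeneous of degree $-\lambda$, and have no common zero. Fix a smooth $\zeta$ with $\zeta=0$ on $[0,\frac12]$ and $\zeta=1$ on $[1,\infty)$. The truncations $K^j_\eta(x,y)=\zeta(|x-y|/\eta)K^j(x-y)$ satisfy \eqref{eq:kernel} uniformly in $\eta$. For such a family, the norm and the testing constants denote suprema over $j$ and $\eta>0$.

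\begin{theorem}\label{thm:main}
For a smooth standard kernel,
\begin{equation}\label{eq:main}
 \Nn\leq C_{d,m}\,(C_KA+\Tt+\Tt^*).
\end{equation}
For an elliptic family, if $\tr\Sigma$ and $\tr\Omega$ have no common point mass, then $\Nn\simeq A+\Tt+\Tt^*$. The constants depend only on $d$, $m$ and the family.
\end{theorem}

We normalize $C_K=1$. Write $T_k$ for the operator with a scalar kernel $k$ in place of $K$. Computing the Hilbert--Schmidt norm gives, for bounded Borel sets $E,F$,
\begin{equation}\label{eq:HS}
 \|\one_ET_k\one_F\|\leq\sup_{E\times F}|k|\;\big(\tr\Omega(E)\Sigma(F)\big)^{1/2}.
\end{equation}

Let $\D=\bigcup_{k\geq0}\D_k$ and $\D'=\bigcup_{k\geq0}\D'_k$ be two dyadic grids, in which generation $k$ has side length $2^{-k}$. For $I\in\D$, let $\Pp_I\subset L^2(\Sigma)$ be the space of test functions $\one_IP$ in \eqref{eq:testing}. Let $E_I$ be the orthogonal projection onto $\Pp_I$, and set
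$$
 \Delta_I=\sum_{L\in\ch(I)}E_L-E_I,\qquad E_k=\sum_{I\in\D_k}E_I,\qquad E_{-1}=0,\qquad\Delta_k=E_{k+1}-E_k.
$$
The $\Delta_I$ are mutually orthogonal projections, and $E_k$ increases strongly to the identity. Primes denote the same objects for $\D'$ and $L^2(\Omega)$.

For $R\in\D'$, let $k_R(x,y)$ be $K(x,y)$ minus its Taylor polynomial of degree $d$ in $x$ at $c_R$. The projection $\Delta'_R$ annihilates polynomials of degree at most $d$. Hence, if $\dist(F,R)\geq\delta\geq\ell(R)$, then
\begin{equation}\label{eq:Taylor}
 \Delta'_RT\one_F=\Delta'_RT_{k_R}\one_F,\qquad
 |k_R|+\delta|\nabla_yk_R|\lesssim\frac{\ell(R)^{d+1}}{\delta^{\lambda+d+1}}\quad\text{on }R\times F.
\end{equation}

\section{Averages with tails}\label{sec:tails}

Fix $I_0\in\D_0$ and assume that $\Sigma$ is carried by $I_0$. In this section all cubes, including ancestors, are dyadic subcubes of $I_0$. Quantities indexed by $\widehat I_0$ are zero.

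Put $\eps=2^{-2d-1}$ and $\rho=2^d\eps\leq\frac14$. Define
$$
 p_I=\sum_{u\geq0}\eps^u\one_{I^{(u)}}=\one_I+\eps p_{\widehat I},\qquad
 G_I=\int p_I\,d\Sigma,\qquad|e|_I^2=\langle G_Ie,e\rangle.
$$
Then $p_I\leq2$ and $\sum_{L\in\ch(I)}p_L=\one_I+\rho p_I$. It follows that
\begin{equation}\label{eq:p}
 (1+\rho)p_I=\sum_{L\in\ch(I)}p_L+\eps p_{\widehat I},\qquad
 \sum_{L\in\ch^t(I)}p_L\leq2p_I.
\end{equation}
Since $\lambda\leq d$, we also have
\begin{equation}\label{eq:tailA}
 \tr\Omega(\widehat I)G_I\leq\sum_{u\geq0}\eps^uA^2\big(2^{u+1}\ell(I)\big)^{2\lambda}\lesssim A^2\ell(I)^{2\lambda}.
\end{equation}

Every vector $\int d\Sigma\,\phi$ lies in the range of $\Sigma(I_0)$, and every $G_I$ is invertible on that range. We take all constant vectors and inverses there. For $f\in L^2(\Sigma)$, define
$$
 F_I=G_I^{-1}\int p_I\,d\Sigma\,f,\qquad W_I=F_I-F_{\widehat I},\qquad Z_I=E_If-\one_IF_I.
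$$
We write $F_I(f)$ and $Z_I(f)$ when the function varies. By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
 |F_I|_I^2\leq\int p_I\langle d\Sigma\,f,f\rangle,\qquad
 \Big|G_I^{-1/2}\int_Id\Sigma\,\phi\Big|\leq\|\one_I\phi\|.
\end{equation}
Finally, put $\mathcal C_IY=\one_I\big(Y-G_I^{-1}\int_Id\Sigma\,Y\big)$. This operator maps $\Pp_{\widehat I}$ into $\Pp_I$.

\subsection{Square function estimates}

\begin{lemma}\label{lem:energy}
Each $\mathcal C_I$ is a contraction on $L^2(\Sigma)$. We have $Z_{I_0}=\mathcal C_{I_0}E_0f$ and
\begin{equation}\label{eq:recursion}
 Z_L=\mathcal C_L(Z_I+\Delta_If),\qquad L\in\ch(I).
\end{equation}
Moreover,
\begin{equation}\label{eq:energy}
 \sum_I|W_I|_I^2\leq\|f\|^2,\qquad
 \Big|G_I^{-1/2}\int_Id\Sigma\,(f-F_I)\Big|\leq|W_I|_I.
\end{equation}
\end{lemma}

\begin{proof}
If $W=G_I^{-1}\int_Id\Sigma\,Y$, then
\begin{equation}\label{eq:contraction}
 \|\mathcal C_IY\|^2=\|\one_IY\|^2-2|W|_I^2+\langle\Sigma(I)W,W\rangle\leq\|\one_IY\|^2-|W|_I^2.
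\end{equation}
The identity $p_I=\one_I+\eps p_{\widehat I}$ gives
$$
 G_IW_I=\int_Id\Sigma\,(f-F_{\widehat I})=\int_Id\Sigma\,(E_If-F_{\widehat I}).
$$
Thus $Z_I=\mathcal C_I(E_If-F_{\widehat I})$, which proves the formulas for $Z$. Since $Z_I\perp\Delta_If$, \eqref{eq:contraction} gives
$$
 \sum_{L\in\ch(I)}\big(\|Z_L\|^2+|W_L|_L^2\big)\leq\|Z_I\|^2+\|\Delta_If\|^2,
 \qquad\|Z_{I_0}\|^2+|W_{I_0}|_{I_0}^2\leq\|E_0f\|^2.
$$
Summing over generations proves the first estimate in \eqref{eq:energy}. For the second, note that $\int_Id\Sigma\,(f-F_I)=(G_I-\Sigma(I))W_I$ and $0\leq G_I-\Sigma(I)\leq G_I$.
\end{proof}

For $n\geq0$, put
$$
 b_n(I)^2=\sum_{t=0}^n\sum_{L\in\ch^t(I)}\big(|W_L|_L^2+\|\Delta_Lf\|^2\big).
$$
Lemma~\ref{lem:energy} gives
\begin{equation}\label{eq:b}
 \sum_Ib_n(I)^2\leq2(n+1)\|f\|^2.
\end{equation}

\begin{lemma}\label{lem:Lip}
Let $S\in\D_i$ and $s\geq0$, and let $J$ be a cube. If $|k|+\ell(S)|\nabla_yk|\leq1$ on $J\times S$, then
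$$
 \big\|\one_JT_k\big(\one_S(E_{i+s}f-F_S)\big)\big\|_\Omega
 \lesssim\big(\tr\Omega(J)G_S\big)^{1/2}\sum_{t\geq0}2^{-t}(t+2)\,b_{s+t}(S).
$$
\end{lemma}

\begin{proof}
Put $\kappa_S(x)=k(x,c_S)$, and $\kappa_L(x)=k(x,c_L)-k(x,c_{\widehat L})$ for $L\subsetneq S$. Then $k(x,y)=\sum_{L\subset S}\kappa_L(x)\one_L(y)$ uniformly, and $|\kappa_L|\lesssim2^{-t}$ for $L\in\ch^t(S)$. For such $L$, put
$$
 \xi_L=G_L^{-1/2}\int_Ld\Sigma\,(E_{i+s}f-F_S).
$$
The integral is unchanged if the integrand is replaced by
$$
 (E_{i+s}f-E_{i+t}f)+(f-F_L)+(F_L-F_S).
$$
We take the $\ell^2$ norm over $L\in\ch^t(S)$ and use \eqref{eq:CS} and \eqref{eq:energy}. The first term contributes at most $b_{s+t}(S)$ and the second at most $b_t(S)$. The third contributes at most
$$
 \sum_{u=1}^t\Big\|\sum_{L\in\ch^u(S)}\one_LW_L\Big\|\leq t\,b_t(S).
$$
By Cauchy--Schwarz and \eqref{eq:p}, the generation $t$ part of the function to be estimated has norm at most a constant times
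$$
 2^{-t}\sum_{L\in\ch^t(S)}\big(\tr\Omega(J)G_L\big)^{1/2}|\xi_L|
 \leq2^{-t}\big(2\tr\Omega(J)G_S\big)^{1/2}(t+2)\,b_{s+t}(S).
$$
Sum over $t$.
\end{proof}

\subsection{Two embedding lemmas}

We use the following form of an argument in \cite{CT}. If $G>0$ and $0\leq D\leq G$ on a Hilbert space of dimension $n$, then
\begin{equation}\label{eq:Lagrange}
 G^{-1}=\sum_{t=1}^nc_t\,(G+tD)^{-1}\qquad\text{for some scalars }|c_t|\leq C_n.
\end{equation}
Indeed, we may assume that $G=1$. Then $\det(1+tD)(1+tD)^{-1}$ is a polynomial in $t$ of degree at most $n-1$, and $1\leq\det(1+tD)\leq(1+t)^n$. Lagrange's formula recovers its value at $0$ from its values at $1,\dots,n$.

In the next two lemmas, $M_J$ and $\Lambda_J$ are linear maps into a Hilbert space.

\begin{lemma}\label{lem:embF}
Suppose that, for every cube $I$ and every vector $e$,
$$
 \sum_{J\subset I}\|M_Je\|^2\leq\sum_{u\geq0}2^{-u/4}\eps^u\|\one_{I^{(u)}}e\|^2.
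$$
Then $\sum_J\|M_JF_J\|^2\lesssim\|f\|^2$.
\end{lemma}

\begin{proof}
Consider the matrix measures $\nu_k=\sum_{j\geq k}\sum_{J\in\D_j}M_J^*M_J\,\delta_{c_J}$. For $I\in\D_k$, the hypothesis gives
$$
 D_I:=\int p_I\,d\nu_k\leq\sum_{u,v\geq0}2^{-u/4}\eps^{u+v}\Sigma(I^{(u+v)})\leq CG_I.
$$
After dividing all $M_J$ by a constant, we may assume that $D_I\leq G_I$.

The function
$$
 \Phi(G,x)=\langle G^{-1}x,x\rangle=\sup_e\big(2\operatorname{Re}\langle x,e\rangle-\langle Ge,e\rangle\big)
$$
is subadditive and positively homogeneous in the pair $(G,x)$. Put $x_I=\int p_I\,d\Sigma\,f$. For a finite positive matrix measure $\nu$, let
$$
 \beta_k(\nu)=\sum_{I\in\D_k}\Phi\Big(\int p_I\,d(\Sigma+\nu),\,x_I\Big),\qquad\beta_{-1}(\nu)=0.
$$
By \eqref{eq:CS} and \eqref{eq:p}, $0\leq\beta_k(\nu)\leq2\|f\|^2$. The identity in \eqref{eq:p} gives $(1+\rho)\beta_k\leq\beta_{k+1}+\rho\beta_{k-1}$. By induction, $\beta_k(\nu)$ is nondecreasing in $k$.

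Fix $t\geq1$ and put $e_I=(G_I+tD_I)^{-1}x_I$. This is the maximizing vector in the term of $\beta_k(t\nu_k)$ indexed by $I$. We use it as a competitor in $\beta_k(t\nu_{k+1})$. Since $\int p_I\,d(\nu_k-\nu_{k+1})\geq M_I^*M_I$, we obtain
$$
 \beta_{k+1}(t\nu_{k+1})\geq\beta_k(t\nu_{k+1})\geq\beta_k(t\nu_k)+t\sum_{I\in\D_k}\|M_Ie_I\|^2.
$$
Hence $\sum_I\|M_I(G_I+tD_I)^{-1}x_I\|^2\leq2\|f\|^2$. Now apply \eqref{eq:Lagrange} on each cube.
\end{proof}

\begin{lemma}\label{lem:embZ}
Let $\Lambda_J$ have norm at most one on $\Pp_J$. Suppose that
$$
 \sum_{L\subset J}\|\Lambda_LZ_L(Y)\|^2\leq\|Y\|^2\qquad\text{for all $J$ and all }Y\in\Pp_J.
$$
Then $\sum_J\|\Lambda_JZ_J(f)\|^2\lesssim\|f\|^2$ for all $f\in L^2(\Sigma)$.
\end{lemma}

\begin{proof}
Let $\mathcal C_{J,J}$ be the identity on $\Pp_J$, and put $\mathcal C_{L,J}=\mathcal C_L\mathcal C_{\widehat L,J}$ for $L\subsetneq J$. We first show that
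\begin{equation}\label{eq:free}
 \langle D_JY,Y\rangle:=\sum_{L\subset J}\|\Lambda_L\mathcal C_{L,J}Y\|^2\lesssim\|Y\|^2,\qquad Y\in\Pp_J.
\end{equation}
Write $Y=Z_J(Y)+\one_Je$ with $e=F_J(Y)$. By \eqref{eq:CS}, $|e|_J^2\leq2\|Y\|^2$. Since $\Delta_LY=0$ for $L\subset J$, \eqref{eq:recursion} gives $\mathcal C_{L,J}Z_J(Y)=Z_L(Y)$. The hypothesis controls this part.

For the constant part, $\mathcal C_Le=\eps\one_LG_L^{-1}G_{\widehat L}e$. Hence $\mathcal C_{L,J}(\one_Je)=\eps^u\one_LG_L^{-1}G_Je$ for $L\in\ch^u(J)$. Since $G_L\geq\Sigma(L)$ and $G_L\geq\eps^uG_J$, this function has squared norm at most $\eps^u|e|_J^2$. The sum over $L\subset J$ is at most $\sum_u\rho^u|e|_J^2$. This proves \eqref{eq:free}. After dividing all $\Lambda_J$ by a constant, we may assume that $0\leq D_J\leq1$.

Now write $Z_J=Z_J(f)$, fix $t\geq1$, and put
$$
 \beta_J=\min_{Y\in\Pp_J}\big(\|Z_J-Y\|^2+t\langle D_JY,Y\rangle\big).
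$$
The minimum is attained at $Y_J=(1+tD_J)^{-1}Z_J$. For $L\in\ch(J)$, use $\mathcal C_LY_J$ as a competitor in $\beta_L$. By \eqref{eq:recursion}, \eqref{eq:contraction} and $\Delta_Jf\perp\Pp_J$,
\begin{align*}
 \sum_{L\in\ch(J)}\beta_L
 &\leq\|Z_J-Y_J+\Delta_Jf\|^2+t\langle D_JY_J,Y_J\rangle-t\|\Lambda_JY_J\|^2\\
 &=\beta_J+\|\Delta_Jf\|^2-t\|\Lambda_JY_J\|^2.
\end{align*}
Also $\beta_{I_0}\leq\|E_0f\|^2$. Summing gives $\sum_J\|\Lambda_J(1+tD_J)^{-1}Z_J\|^2\leq\|f\|^2$. Since $\dim\Pp_J\leq m\binom{2d}{d}$, \eqref{eq:Lagrange} completes the proof.
\end{proof}

\section{Proof of the testing theorem}

\subsection{The triangular estimate}

Put $\gamma=1/(8d+8)$ and let $r\geq1$ be an integer. A cube $R\in\D'_k$ is \emph{good} if
$$
 \dist(R,\partial I)\geq2^{-\gamma(k-j)}\ell(I)\qquad\text{for all }I\in\D_j,\quad0\leq j\leq k-r.
$$
Good cubes of $\D$ are defined symmetrically. For $J\in\D_j$, let $\Qq_J$ be the sum of $\Delta'_R$ over the good $R\in\D'_{j+r}$ contained in $J$. These projections are mutually orthogonal, and $\Qq_J=\Qq_J\one_J$.

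\begin{proposition}\label{prop:triangular}
If $f\in L^2(\Sigma)$ vanishes outside $I_0\in\D_0$, then
$$
 \sum_{j\geq0}\ \sum_{J\in\D_j,\,J\subset I_0}\|\Qq_JTE_jf\|^2\lesssim(A+\Tt)^2\|f\|^2.
$$
\end{proposition}

\begin{proof}
We use \eqref{eq:testing} only on subcubes of $I_0$, so we may replace $\Sigma$ by its restriction to $I_0$. Put $M_Je=\Qq_JT(\one_{I_0}e)$. In the notation of Section~\ref{sec:tails},
\begin{equation}\label{eq:split}
 \Qq_JTE_jf=M_JF_J+\Qq_JTZ_J+\mathcal E_Jf,\qquad
 \mathcal E_Jf=\Qq_JT\big(\one_{I_0\setminus J}(E_jf-F_J)\big).
\end{equation}

\emph{The error term.} The set $I_0\setminus J$ is the union of the siblings $S$ of the cubes $J^{(s)}$, $0\leq s<j$. Fix such an $S$. Every cube $R$ in the definition of $\Qq_J$ satisfies
$$
 \ell(R)=2^{-(s+r)}\ell(S),\qquad\dist(R,S)\geq2^{-\gamma(s+r)}\ell(S).
$$
Since $\gamma(\lambda+d+2)\leq\frac14$, \eqref{eq:Taylor} gives $\Qq_JT\one_S=\Qq_JT_k\one_S$, where $k(x,y)=\sum_R\one_R(x)k_R(x,y)$ satisfies
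\begin{equation}\label{eq:smallk}
 |k|+\ell(S)|\nabla_yk|\lesssim2^{-(d+3/4)s}\ell(S)^{-\lambda}\quad\text{on }J\times S.
\end{equation}
Put $a_{J,S}^2=\ell(S)^{-2\lambda}\tr\Omega(J)G_S$. By \eqref{eq:HS} and \eqref{eq:tailA},
\begin{equation}\label{eq:a}
 \|\Qq_JT\one_S\|\lesssim2^{-(d+3/4)s}a_{J,S},\qquad
 \sum_{J\in\ch^{s+1}(\widehat S)}a_{J,S}^2\lesssim A^2.
\end{equation}

On $S$, write $E_jf-F_J=(E_jf-F_S)+(F_S-F_J)$. Lemma~\ref{lem:Lip} and \eqref{eq:smallk} apply to the first term. For the second,
$$
 F_S-F_J=W_S-\sum_{J\subset L\subset J^{(s)}}W_L,
$$
and $\Sigma(S)\leq\Sigma(\widehat S)\leq\eps^{-s-1}G_L$ for each $L$ in the sum. Hence
$$
 \|\one_S(F_S-F_J)\|\lesssim2^{(d+1/2)s}(s+2)\,b_{s+1}(\widehat S).
$$
Together with \eqref{eq:a}, these bounds give
$$
 \big\|\Qq_JT\big(\one_S(E_jf-F_J)\big)\big\|
 \lesssim a_{J,S}\,2^{-s/4}(s+2)\sum_{t\geq0}2^{-t}(t+2)\,b_{s+t+1}(\widehat S).
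$$
For fixed $s$ and $t$, take the $\ell^2$ norm over $J$ and $S$, using \eqref{eq:a} and \eqref{eq:b}. Then sum over $s$ and $t$. We obtain
\begin{equation}\label{eq:error}
 \sum_J\|\mathcal E_Jf\|^2\lesssim A^2\|f\|^2.
\end{equation}

\emph{The paraproduct.} Fix $I\subset I_0$ and a vector $e$. Testing gives $\sum_{J\subset I}\|\Qq_JT(\one_Ie)\|^2\leq\Tt^2\|\one_Ie\|^2$. If $S$ is a sibling of $I^{(u)}$, then summing \eqref{eq:a} over $s\geq u$ gives
$$
 \sum_{J\subset I}\|\Qq_JT(\one_Se)\|^2\lesssim2^{-(2d+3/2)u}A^2\|\one_{I^{(u+1)}}e\|^2.
$$
By the triangle inequality and Cauchy--Schwarz in $u$,
$$
 \sum_{J\subset I}\|M_Je\|^2\lesssim(A+\Tt)^2\sum_{u\geq0}2^{-(2d+5/4)u}\|\one_{I^{(u)}}e\|^2.
$$
Since $2^{-(2d+5/4)}=2^{-1/4}\eps$, Lemma~\ref{lem:embF} yields
\begin{equation}\label{eq:para}
 \sum_J\|M_JF_J\|^2\lesssim(A+\Tt)^2\|f\|^2.
\end{equation}

\emph{The remaining term.} Let $\Lambda_J$ be the restriction of $\Qq_JT$ to $\Pp_J$. Its norm is at most $\Tt$. Take $Y\in\Pp_J$ and apply \eqref{eq:split} to $f=Y$ and a cube $L\subset J$. The projection at the generation of $L$ fixes $Y$, so
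$$
 \Lambda_LZ_L(Y)=\Qq_LTY-M_LF_L(Y)-\mathcal E_LY.
$$
Testing, \eqref{eq:para} and \eqref{eq:error} give $\sum_{L\subset J}\|\Lambda_LZ_L(Y)\|^2\lesssim(A+\Tt)^2\|Y\|^2$. Lemma~\ref{lem:embZ} now bounds the middle term in \eqref{eq:split} for every $f$.
\end{proof}

\subsection{The upper estimate}

We deduce \eqref{eq:main} by the averaging and surgery arguments of \cite{NTVTb}. Assume that its right side is finite. Put $\Nn_a=\sup_{\ell(Q)=a}\|\one_QT\one_Q\|$. This is finite by \eqref{eq:HS}, because $K$ is bounded. It suffices to bound $\Nn_a$ uniformly in $a$, and by dilation we may take $a=1/(8d)$.

Divide a cube of side $2$ into cubes of side $a/3$. Use $\Nn_a$ for pairs that touch and \eqref{eq:HS} for the others. This gives
\begin{equation}\label{eq:N2}
 \Nn_2\lesssim\Nn_a+A.
\end{equation}

Let $f\in L^2(\Sigma)$ and $g\in L^2(\Omega)$ be unit vectors that vanish outside a cube $Q_0$ of side $a$. Translate the standard grid by two independent uniform vectors in $[0,1)^d$ to obtain $\D$ and $\D'$. With probability at least $\frac34$, there are cubes $I_0\in\D_0$ and $I_0'\in\D_0'$ that both contain $Q_0$.

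Let $g_{\rm b}$ be the sum of $\Delta'_Rg$ over the cubes that are not good, and put $g_{\rm g}=g-g_{\rm b}$. For $0<\tau<1$, let $\Gamma_k$ be the $\tau2^{-k}$-neighborhood of the boundaries of the cubes in $\D_{k+1}$. Given $\D'$, a cube of $\D'$ fails to be good with probability $O(2^{-\gamma r})$, and a point lies in $\Gamma_k$ with probability $O(\tau)$. By Chebyshev's inequality, we can fix grids for which $I_0,I_0'$ exist,
\begin{equation}\label{eq:bad}
 \|g_{\rm b}\|^2\lesssim2^{-\gamma r},\qquad\sum_{k\geq-1}\|\one_{\Gamma_k}\Delta'_kg\|^2\lesssim\tau,
\end{equation}
and the symmetric estimates hold for $f$.

All functions below vanish outside $I_0\cup I_0'$, which lies in a cube of side $2$. Thus
$$
 |\langle Tf,g\rangle-\langle Tf_{\rm g},g_{\rm g}\rangle|\lesssim2^{-\gamma r/2}\Nn_2.
$$
Expand $\langle Tf_{\rm g},g_{\rm g}\rangle=\sum_{j,k\geq-1}\langle T\Delta_jf_{\rm g},\Delta'_kg_{\rm g}\rangle$, as a limit of the sums over $j,k\leq n$.

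The terms with $j<k-r$ add up to $\sum_{k\geq r}\langle TE_{k-r}f_{\rm g},\Delta'_kg_{\rm g}\rangle$. A good cube of generation $k\geq r$ that meets $Q_0$ lies in some $J\in\D_{k-r}$ with $J\subset I_0$. Proposition~\ref{prop:triangular} therefore bounds this sum by $C(A+\Tt)$. By symmetry, the terms with $k<j-r$ contribute at most $C(A+\Tt^*)$.

Now let $j\leq k\leq j+r$. Write
$$
 \Delta_jf_{\rm g}=\sum_{I\in\D_{k+1}}h_I,\qquad\Delta'_kg_{\rm g}=\sum_{R\in\D'_k}\phi_R,
$$
where $h_I\in\Pp_I$ and each $\phi_R$ is $\Delta'_Rg$ or zero. If $\dist(I,R)\geq2^{-k}$, then \eqref{eq:Taylor} and \eqref{eq:HS} give
$$
 |\langle Th_I,\phi_R\rangle|\lesssim A\,\big(2^k\dist(I,R)\big)^{-d-1}\|h_I\|\,\|\phi_R\|.
$$
Otherwise, split $R$ into $R\cap I$, $R\setminus(I\cup\Gamma_k)$ and a subset of $\Gamma_k$. Use testing on the first set and \eqref{eq:HS} on the second. This gives
$$
 |\langle Th_I,\phi_R\rangle|\lesssim\|h_I\|\big((\Tt+\tau^{-d}A)\|\phi_R\|+\Nn_2\|\one_{\Gamma_k}\phi_R\|\big).
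$$
When $k=-1$ there is just one pair, $I=I_0$ and $R=I_0'$ with $\phi_R=E_0'g$, and the last estimate applies to it.

Sum over $I$ and $R$ by Schur's test. Then sum over $j$ and $k$ by Cauchy--Schwarz and \eqref{eq:bad}. The terms with $k<j\leq k+r$ are symmetric. Taking the supremum over $f,g$ and using \eqref{eq:N2}, we obtain
$$
 \Nn_a\leq C_{r,\tau}(A+\Tt+\Tt^*)+C\big(2^{-\gamma r/2}+r\tau^{1/2}\big)\Nn_a.
$$
Choose first $r$ and then $\tau$ so that the last term can be absorbed. This proves \eqref{eq:main}.

\begin{remark}\label{rem:spaces}
The proof allows smaller spaces of polynomials in the testing conditions. They may differ for $\Sigma$ and $\Omega$, and may depend on the side length. They must contain the constants and must not shrink as the side length decreases. For \eqref{eq:Taylor}, the $\Omega$-space of $Q$ must contain the Taylor polynomial of $K(\cdot,y)$ at $c_Q$ whenever $\dist(y,Q)\geq\ell(Q)$. The $\Sigma$-space must have the same property for $\overline{K(x,\cdot)}$. Nothing else was used.
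\end{remark}

\subsection{The lower estimate}

Clearly $\Tt,\Tt^*\leq\Nn$. To bound $A$ for an elliptic family, we use the Schur multiplier argument of \cite{LT,IPT}. Take $\chi\in C_c^\infty(\R^d)$ equal to one on $[-1,1]^d$, and put
$$
 \mu_j=\chi\,\overline{K^j}\Big/\sum_i|K^i|^2.
$$
This is a cutoff of a smooth homogeneous function of degree $\lambda>0$. A decomposition into dyadic annuli shows that $\widehat\mu_j\in L^1$. Multiplying a kernel by $\mu_j((x-y)/\ell)$ thus amounts to integrating conjugations by unimodular functions against $\widehat\mu_j$. Hence the kernel
$$
 \sum_j\mu_j\Big(\frac{x-y}\ell\Big)K^j_\eta(x,y)=\ell^{-\lambda}\chi\Big(\frac{x-y}\ell\Big)\zeta\Big(\frac{|x-y|}\eta\Big)
$$
defines an operator of norm at most $C\Nn$.

Take $\ell=\ell(Q)$, pair with $\one_Qe$ and $\one_Qe'$, and let $\eta\to0$. The diagonal is a null set because there is no common point mass. Therefore
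$$
 |\langle\Sigma(Q)e,\Omega(Q)e'\rangle|\lesssim\Nn\,\ell(Q)^\lambda\,|\Sigma(Q)^{1/2}e|\,|\Omega(Q)^{1/2}e'|.
$$
It follows that $\|\Omega(Q)^{1/2}\Sigma(Q)^{1/2}\|\lesssim\Nn\ell(Q)^\lambda$, and so $A\lesssim\Nn$. This completes the proof of Theorem~\ref{thm:main}.

\section{The commutator theorem}

Let $U,V,B$ be as in the introduction, and let $\lambda=d$. For a smooth standard kernel, put
$$
 C_Bf(x)=\int K(x,y)(B(x)-B(y))f(y)\,dy.
$$
Let $C_B^*$ be the adjoint for the unweighted pairing. Let $\Tt_B,\Tt_B^*$ be the best constants in
\begin{align*}
 \|\one_QC_Bf\|_{L^2(V)}&\leq\Tt_B\|f\|_{L^2(U)},&f&=\one_QU^{-1}(P_0+B^*P_1),\\
 \|\one_QC_B^*g\|_{L^2(U^{-1})}&\leq\Tt_B^*\|g\|_{L^2(V^{-1})},&g&=\one_QV(P_0+BP_1).
\end{align*}

\begin{theorem}\label{thm:comm}
For every smooth standard kernel,
$$
 \|C_B\|_{L^2(U)\to L^2(V)}\lesssim C_K\sup_Q\widehat\omega_Q(B)+\Tt_B+\Tt_B^*.
$$
For an elliptic family, with suprema over its members and truncations, the two sides are comparable.
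\end{theorem}

\begin{proof}
We factor the symbol by a variant of the block construction in \cite{IPT}. Put
$$
 u=\begin{pmatrix}I_m\\B\end{pmatrix},\qquad v=\begin{pmatrix}B&-I_m\end{pmatrix},\qquad
 d\Sigma=uU^{-1}u^*\,dy,\qquad d\Omega=v^*Vv\,dx.
$$
These $2m\times2m$ measures are locally finite and have no point masses. Since $v(x)u(y)=B(x)-B(y)$, we have $\tr\Omega(Q)\Sigma(Q)=|Q|^2\widehat\omega_Q(B)^2$.

The maps $\phi\mapsto U^{-1}u^*\phi$ and $\psi\mapsto Vv\psi$ are unitary from $L^2(\Sigma)$ onto $L^2(U)$ and from $L^2(\Omega)$ onto $L^2(V^{-1})$. They commute with multiplication by indicators, and
$$
 \langle T\phi,\psi\rangle_\Omega=\int\big\langle C_B(U^{-1}u^*\phi),Vv\psi\big\rangle\,dx.
$$
They carry the polynomial test functions onto the two families above. Apply Theorem~\ref{thm:main} with $2m$ in place of $m$.
\end{proof}

\section{Testing on indicators}

In this section $\Sigma=\sigma$ and $\Omega=\omega$ are scalar. Note that $A\lesssim\mathcal A$.

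\begin{theorem}\label{thm:indicator}
Suppose that $\sigma$ and $\omega$ have no common point mass.
\begin{enumerate}
\item If $d=1$ and $K$ is a smooth standard kernel, then $\Nn\lesssim C_K\mathcal A+\Tt_0+\Tt_0^*$.
\item If $\R^2=\C$, $\lambda\in\{1,2\}$ and $K(x,y)=(x-y)^{-\lambda}$, then $\Nn\simeq\mathcal A+\Tt_0+\Tt_0^*$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:zeros}
Let $d\leq2$ and $C_K=1$. Let $Z\subset\R^d$ consist of one or two points, and let $P$ be a polynomial with $|\nabla P|\lesssim|P|/\dist(\cdot,Z)$. Then, for every cube $Q$,
$$
 \|\one_QT(\one_QP)\|_\omega\lesssim(\mathcal A+\Tt_0)\|\one_QP\|_\sigma.
$$
\end{lemma}

\begin{proof}
The maximal dyadic subcubes $R$ of $Q$ with $\dist(R,Z)\geq10\ell(R)$ partition $Q\setminus Z$. For each $R$ there is a cube $R^*$ with $3R\cap Q\subset R^*\subset5R\cap Q$: translate $3R$ into $Q$, or take $R^*=Q$ if $3R$ is too large. The cubes $R^*$ have bounded overlap. On $R^*$ we have $|P|\simeq|P(c_R)|$ and $|\nabla P|\lesssim|P(c_R)|/\ell(R)$. For $x\in R$,
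$$
 T(\one_QP)(x)=P(x)\,T\one_{R^*}(x)+\int_{R^*}K(x,y)(P(y)-P(x))\,d\sigma(y)+T(\one_{Q\setminus R^*}P)(x).
$$
For $x\in Z$, use this formula with $R^*$ empty.

On $R$, the first term has norm at most $C\Tt_0\|\one_{R^*}P\|_\sigma$. In the second term, consider the part with $|x-y|\simeq2^{-n}\ell(R)$. Applying \eqref{eq:HS} on cubes of that size bounds its norm on $R$ by $C2^{-n}A\|\one_{R^*}P\|_\sigma$. Sum over $n$, and then sum the squares over $R$.

In the third term, let $z\in Z$ be nearest to $x$. Either $x=z$, or $R\neq Q$ and $|x-y|\geq\ell(R)\gtrsim|x-z|$. The kernel is therefore at most
$$
 C\sum_{z\in Z}\big(|x-z|+|y-z|\big)^{-\lambda}.
$$
The point $(z,z)$ is null for $\omega\times\sigma$. By the two-measure Hardy inequality \cite{Muck} (see also \cite{Hyt}), the operator with kernel $|x-z|^{-\lambda}\one_{|y-z|\leq|x-z|}$, $x\neq z$, has squared norm at most
$$
 4\sup_{t>0}\ \sigma\{|y-z|\leq t\}\int_{|x-z|\geq t}|x-z|^{-2\lambda}\,d\omega(x)\lesssim\mathcal A^2.
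$$
The region $|y-z|>|x-z|$ is handled by duality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indicator}]
When $d=1$, Lemma~\ref{lem:zeros} applies to every polynomial of degree one, with $Z$ the real part of its zero. Apply it to $T$ and $T^*$, and use Theorem~\ref{thm:main}.

For (2), fix a truncation $K_\eta$ and use Remark~\ref{rem:spaces}. On squares with $\ell(Q)\leq\eta$, keep all polynomials of degree at most two. There \eqref{eq:HS} bounds the testing constants by $CA$.

On larger squares, take holomorphic polynomials for $\omega$ and antiholomorphic polynomials for $\sigma$, of degree at most two. This is allowed because $K_\eta(x,y)=(x-y)^{-\lambda}$ for $|x-y|\geq\eta$. A nonconstant polynomial of either type satisfies the hypothesis of Lemma~\ref{lem:zeros}, with $Z$ its zero set. This proves the upper estimate uniformly in $\eta$.

Conversely, $A\lesssim\Nn$ by Theorem~\ref{thm:main}. If $\eta\leq r$ and $|x-z|\geq10r$, then $|T\one_{B(z,r)}(x)|\gtrsim\sigma(B(z,r))|x-z|^{-\lambda}$. This estimate and its dual give $\mathcal A\lesssim A+\Nn\lesssim\Nn$.
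\end{proof}

\section{Kernels with fewer derivatives}

\begin{theorem}\label{thm:counter}
Let $\lambda=d\geq2$. For every $n$ there are finite measures $\sigma_n,\omega_n$ and a smooth bounded kernel $K_n$ with the following properties, where $C$ depends only on $d$.
\begin{enumerate}
\item The kernel satisfies \eqref{eq:kernel} for $|\alpha|+|\beta|\leq d-1$ with $C_K\leq C$. It defines an operator of norm at most $C$ on $L^2(dx)$.
\item $\mathcal A+\Tt+\Tt^*\leq C$.
\item $\Nn\geq\sqrt n$.
\end{enumerate}
\end{theorem}

We place masses in the gaps of a Cantor set, as in the example of Lacey, Sawyer and Uriarte-Tuero \cite{LSU}, and iterate this construction inside the gaps.

\subsection{The construction}

All measures lie on the segment $[-\frac12,\frac12]$ of the first axis. A \emph{model of order $n$} consists of $\sigma_n,\omega_n,K_n$ and a real function $g_n\in C_c^\infty(B(0,1))$ of norm one in $L^2(\omega_n)$. Let $\sigma_0=0$ and $K_0=0$. Let $\omega_0$ be the uniform probability measure on $d+2$ points, and choose $g_0$ orthogonal to all polynomials of degree at most $d$.

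To make a \emph{copy} of a model on an interval $F$ with parameter $s$, map the segment affinely onto $F$. Then multiply $\sigma_n$ by $s$, $\omega_n$ by $o=|F|^{2d}/s$, $K_n$ by $|F|^{-d}$ and $g_n$ by $o^{-1/2}$. Here $|F|$ denotes length. The copied operator is unitarily equivalent to the original.

Suppose that the model of order $n-1$ is given. Choose $N=N_n\geq4^n$ so large that $\theta=(8N)^{-1/(2d)}$ satisfies
$$
 \theta\,(1+\|g_{n-1}\|_{C^d})\leq2^{-n}/100.
$$
Let $\mu$ be the middle-thirds Cantor probability measure on the segment. Let $\mathcal I$ be the family of its intervals of generations $0,\dots,N-1$, so that $\sum_{I\in\mathcal I}\mu(I)=N$. At the center of each $I\in\mathcal I$, place a copy of order $n-1$, of length $\theta|I|$, with $s=\mu(I)/(4N)$. For this copy $o=|I|^{2d}/(2\mu(I))$. Denote its function by $g^I$.

Let $\omega_n$ be the sum of the copies of $\omega_{n-1}$, and let $\sigma_n$ be $\mu$ plus the sum of the copies of $\sigma_{n-1}$. By induction, $\sigma_n(I)\leq\frac43\mu(I)$ for every Cantor interval $I$.

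Fix a smooth $0\leq\chi\leq1$ that equals one for $\frac16\leq|y|\leq\frac12$ and is supported where $\frac1{10}\leq|y|\leq\frac35$. Put $\chi_I(y)=\chi((y-c_I)/|I|)$. On the support of $\sigma_n$, this is the indicator of the two outer thirds of $I$. Define
$$
 g_n=\sum_{I\in\mathcal I}\Big(\frac{\mu(I)}N\Big)^{1/2}g^I,\qquad
 H(x,y)=\sum_{I\in\mathcal I}\frac{g^I(x)\chi_I(y)}{(N\mu(I))^{1/2}}.
$$
Let $K_n$ be $H$ plus the sum of the copies of $K_{n-1}$, and let $T_n$ be the corresponding operator.

\subsection{Proof of Theorem~\ref{thm:counter}}

\emph{The kernel estimates.} The term of $H$ indexed by $I$ equals
$$
 4\theta^d|I|^{-d}\,g_{n-1}\Big(\frac{x-c_I}{\theta|I|}\Big)\chi_I(y).
$$
It is supported where $|x-y|\simeq|I|$. Different terms have disjoint supports in $x$, and so do different copies of $K_{n-1}$. Each derivative in $x$ costs one factor $\theta^{-1}$. By the choice of $\theta$, $H$ satisfies the estimates in (1) with constant $C2^{-n}$. Its unweighted operator is pointwise at most $C2^{-n}$ times the Hardy--Littlewood maximal function. Induction proves (1).

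\emph{The norm.} The function $T_n^*g_n$ is $N^{-1}\sum_I\chi_I$ plus the copies of $T_{n-1}^*g_{n-1}$ with coefficients $(\mu(I)/N)^{1/2}$. By induction all terms are nonnegative. The first equals one on the Cantor set. Hence $\|T_n^*g_n\|^2\geq1+\|T_{n-1}^*g_{n-1}\|^2$, which proves (3).

\emph{The Poisson condition.} Form a tree whose nodes are the Cantor intervals of all the nested copies, together with the copies of order zero. Let $s_I$ be the mass of $I$ for the Cantor measure of its own copy. For a copy of order zero, let $s_I$ be its parameter. Put $o_I=|I|^{2d}/s_I$.

Both $s_I$ and $o_I$ decrease by a factor of at least two from a node to a child. We have $\sigma_n(I)\leq\frac43s_I$. We also have $\omega_n(I)\leq o_I$, since the numbers $o$ of the children add up to at most $(\frac12+4\cdot3^{-2d})o_I$. Distinct children of $I$ are at distance at least $|I|/7$.

Given $B(z,r)$, consider the maximal nodes $J$ that have $|J|\leq r$ or are of order zero. They carry both measures and are $r/7$-separated, so boundedly many meet the ball. If such a $J$ meets the ball and $|J|\leq r$, then
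$$
 \int\frac{d\omega_n(x)}{(r+|x-z|)^{2d}}\lesssim\sum_{I\supset J}\frac1{s_I}\leq\frac2{s_J},\qquad
 \int\frac{d\sigma_n(y)}{(r+|y-z|)^{2d}}\lesssim\sum_{I\supset J}\frac1{o_I}\leq\frac2{o_J}.
$$
If $J$ has order zero, then $\sigma_n(J)=0$. In that case only the second estimate is needed, and it holds for any $|J|$. Thus $\mathcal A\leq C$.

\emph{The testing conditions.} Write $T_n=\sum_FH_F$. Here $F$ runs over the model itself and all nested copies of positive order, and $H_F=\one_FH_F\one_F$ is the operator given by the corresponding copy of $H$. In a model,
$$
 \|T_H\phi\|^2\leq\sum_{I\in\mathcal I}\frac1{N\mu(I)}\Big(\int_I|\phi|\,d\sigma_n\Big)^2.
$$
Hence, if $F$ has order $j$ and $F'\subset F$ has order $j-1$, Cauchy--Schwarz gives
\begin{equation}\label{eq:HF}
 \|H_F\|\leq2,\qquad\|\one_{F'}H_F\|+\|H_F\one_{F'}\|\lesssim N_j^{-1/2}\leq2^{-j}.
\end{equation}
Fix a cube $Q$ and a polynomial $P$ of degree at most $d$. The cube meets the axis in an interval.

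On a copy $F$ of order zero, each $K_n(\cdot,y)$ is a multiple of the copy of $g_0$. Such copies inside $Q$ contribute nothing to $T_n^*(\one_QP)$. At most two others meet $Q$, and for these \eqref{eq:HF} gives $\|\one_FT_n\|\lesssim1$. Thus $\Tt^*\leq C$.

For $\Tt$, consider first the copies that contain an endpoint of the interval. They form at most two chains $F_1\supset F_2\supset\cdots$. The compressions of the operators $H_{F_i}$ to the disjoint sets $F_i\setminus F_{i+1}$ form an orthogonal sum, and the remainders are summable by \eqref{eq:HF}. Hence $\|\sum_iH_{F_i}\|\lesssim1$.

Every other copy that meets $Q$ lies in $Q$. Let $F$ be a maximal one. The copies $i$ levels below $F$ are disjoint and have total $\sigma_n$-mass at most $\frac43\,4^{-i}s_F$. Therefore
$$
 \Big\|\sum_{F'\subset F}H_{F'}P\Big\|\lesssim s_F^{1/2}\sup_F|P|\lesssim\|\one_FP\|_{\sigma_n}.
$$
The last step is the equivalence of the $L^2(\mu)$ norm and the supremum norm for polynomials of degree at most $d$ on the segment. The maximal copies are disjoint, so $\Tt\leq C$. This proves (2). \qed

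\begin{thebibliography}{99}

\bibitem{ASU} M. Alexis, E. Sawyer and I. Uriarte-Tuero, \emph{A $T1$ theorem for general smooth Calder\'on--Zygmund operators with doubling weights, and optimal cancellation conditions, II}, J. Funct. Anal. 285 (2023).

\bibitem{BCTW} K. Bickel, A. Culiuc, S. Treil and B. D. Wick, \emph{Two weight estimates with matrix measures for well localized operators}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem{Bloom} S. Bloom, \emph{A commutator theorem and weighted BMO}, Trans. Amer. Math. Soc. 292 (1985).

\bibitem{BYY} F. Bu, D. Yang and W. Yuan, \emph{Sharp matrix-weighted lower bounds for non-degenerate convolution Calder\'on--Zygmund operators}, arXiv:2609.33560.

\bibitem{CT} A. Culiuc and S. Treil, \emph{The Carleson embedding theorem with matrix weights}, Int. Math. Res. Not. (2019).

\bibitem{Hyt} T. Hyt\"onen, \emph{The two-weight inequality for the Hilbert transform with general measures}, Proc. Lond. Math. Soc. 117 (2018).

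\bibitem{HQ} T. Hyt\"onen and X. Quan, \emph{Schatten--Lorentz properties of commutators with matrix weights}, arXiv:2610.16476.

\bibitem{IPT} J. Isralowitz, S. Pott and S. Treil, \emph{Commutators in the two scalar and matrix weighted setting}, J. Lond. Math. Soc. 106 (2022), 1--26.

\bibitem{Lacey} M. Lacey, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, II}, Duke Math. J. 163 (2014).

\bibitem{LSSU} M. Lacey, E. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, I}, Duke Math. J. 163 (2014).

\bibitem{LSSUW} M. Lacey, E. Sawyer, C.-Y. Shen, I. Uriarte-Tuero and B. D. Wick, \emph{Two weight inequalities for the Cauchy transform from $\R$ to $\C_+$}, arXiv:1310.4820.

\bibitem{LSU} M. Lacey, E. Sawyer and I. Uriarte-Tuero, \emph{A two weight inequality for the Hilbert transform assuming an energy hypothesis}, J. Funct. Anal. 263 (2012).

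\bibitem{LW} M. Lacey and B. D. Wick, \emph{Two weight inequalities for Riesz transforms: uniformly full dimension weights}, arXiv:1312.6163.

\bibitem{LL} A. Laukkarinen and E. Lorist, \emph{Sparse domination implies convex body domination}, arXiv:2608.24802.

\bibitem{LLSW} J. Li, C.-W. Liang, C.-Y. Shen and B. D. Wick, \emph{Commutators with two matrix weights}, arXiv:2609.17054.

\bibitem{LT} C. Liaw and S. Treil, \emph{Regularizations of general singular integral operators}, Rev. Mat. Iberoam. 29 (2013).

\bibitem{Muck} B. Muckenhoupt, \emph{Hardy's inequality with weights}, Studia Math. 44 (1972).

\bibitem{NTVTb} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. 190 (2003).

\bibitem{NTV} F. Nazarov, S. Treil and A. Volberg, \emph{Two weight estimate for the Hilbert transform and corona decomposition for non-doubling measures}, arXiv:1003.1596.

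\bibitem{RSW} R. Rahm, E. Sawyer and B. D. Wick, \emph{Weighted Alpert wavelets}, J. Fourier Anal. Appl. 27 (2021).

\bibitem{SSU} E. Sawyer, C.-Y. Shen and I. Uriarte-Tuero, \emph{A two weight theorem for $\alpha$-fractional singular integrals with an energy side condition}, Rev. Mat. Iberoam. 32 (2016).

\end{thebibliography}

\end{document}
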